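\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\def\R{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Sp{\mathbb{S}}
\def\HH{\mathbb{H}}
\def\eps{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\wc}{\rightharpoonup}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Pin}{\Psi_{\rm in}}
\newcommand{\Pout}{\Psi_{\rm out}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Solitary waves with prescribed Hopf invariant]{Solitary waves with prescribed Hopf invariant for Schr\"odinger maps on $\R^3$}
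\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Schr\"odinger map equation, or isotropic Heisenberg ferromagnet,
\[
\pa_t m=m\times\Delta m,\qquad m:\R\times\R^3\to\Sp^2,
\]
and prove that every nontrivial homotopy class contains smooth, exponentially localized solitary waves. They exist for every speed $c>0$ and for all precession frequencies in an interval to the right of $c^2/4$. Each wave consists of a thin twisted vortex ring, sustained by a wide vortex soliton of small amplitude. The proof is variational, and it also allows an easy-axis anisotropy.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the existence of topologically nontrivial solutions $M:\R^3\to\Sp^2$ of the elliptic system
\begin{equation}\label{profile}
\Delta M+|\nabla M|^2M+(\omega+AM_3)(e_3-M_3M)+c\,M\times\pa_3M=0\qquad\text{in }\R^3,
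\end{equation}
with $M(x)\to e_3$ as $|x|\to\infty$. Here $A\ge0$, $c>0$ and $\omega\in\R$. A continuous map with this behaviour at infinity can be regarded as a map from $\Sp^3$ to $\Sp^2$. Its homotopy class is determined by the \emph{Hopf invariant} $\mathcal H(M)\in\Z$, the linking number of two generic fibres.

System \eqref{profile} arises from the Landau--Lifshitz equation
\begin{equation}\label{LL}
\pa_tm=m\times(\Delta m+Am_3e_3)\qquad\text{in }\R\times\R^3,
\end{equation}
which governs the magnetization of a ferromagnet. Our main concern is the isotropic case $A=0$, that is, the Schr\"odinger map equation. If $R_\gamma$ denotes the rotation by the angle $\gamma$ about $e_3$, then the \emph{solitary wave}
\[
m(t,x)=R_{\omega t}\,M(x+cte_3)
\]
solves \eqref{LL} exactly when $M$ solves \eqref{profile}. Besides the Hopf invariant and a momentum, the flow preserves the \emph{energy} and the \emph{mass} (or number of spin reversals)
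\[
E(m)=\frac12\int_{\R^3}\big(|\nabla m|^2+A(1-m_3^2)\big),\qquad N(m)=\int_{\R^3}(1-m_3).
\]

By Derrick's scaling argument, $E$ has no smooth localized critical points other than the constant. It has long been expected that motion can prevent the collapse of a map with $\mathcal H\ne0$. This was proposed by Dzyaloshinskii and Ivanov \cite{DzIv} on the basis of the conservation of mass, and by Papanicolaou \cite{Pap} on the basis of the conservation of momentum. Cooper \cite{Cooper} combined the two and predicted a sequence of travelling and precessing vortex rings, labelled by the Hopf invariant. For $A=0$ he computed those with $\mathcal H=0$ and $\mathcal H=1$ numerically, while finite-size effects left the case $\mathcal H\ge2$ undecided. Further simulations, mostly for $A>0$, are due to Sutcliffe \cite{Sut} and to Borisov and Rybakov \cite{BoRy}.

The rigorous literature deals with other situations. Static maps with $\mathcal H\neq0$ have been obtained by minimization when the energy contains a stabilizing term of higher order, as in the Faddeev model \cite{LinYang} and in frustrated magnets \cite{BaMe}. For the easy-plane equation ($A<0$, with limit on the equator), smooth travelling vortex rings of small speed were constructed in \cite{LinWei}, and weak travelling waves of any subsonic speed in \cite{JuLiWei}; these works do not address the Hopf invariant. In the plane there are precessing solitons for $A>0$ \cite{GuSh}, and for $A=0$ topologically trivial waves were recently found by perturbing the ground state of the cubic Schr\"odinger equation \cite{ChHa,Wei}. The global theory of Schr\"odinger maps on $\R^3$ in \cite{BIKT} covers data which are small in the critical space $\dot H^{3/2}$. We know of no published proof that \eqref{LL} has a solitary wave with $\mathcal H\ne0$.

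We prove that there are such waves in all the homotopy classes.

\begin{theorem}\label{thm: main}
Let $A\ge0$, $c>0$ and $n\in\Z\setminus\{0\}$. There exists $\eps_0>0$, depending only on $|n|$ and $A/c^2$, such that if
\[
0<\omega+A-\frac{c^2}4<\eps_0c^2,
\]
then \eqref{profile} has a solution $M\in C^\infty(\R^3,\Sp^2)$ with $\mathcal H(M)=n$. The function $M-e_3$ and all its derivatives decay exponentially.
\end{theorem}

When $A=0$, the scaling $M\mapsto M(\lambda\,\cdot)$ preserves $\mathcal H$ and $\omega/c^2$, and multiplies $E$ and $N$ by $\lambda^{-1}$ and $\lambda^{-3}$. This has an immediate consequence.

\begin{corollary}
For every $n\ne0$ and every $N_0>0$, the Schr\"odinger map equation on $\R^3$ has solitary waves with Hopf invariant $n$ and mass $N_0$, one for each value of $\omega/c^2$ in an interval. Every nontrivial homotopy class contains global smooth solutions for which $\sup_t\|m(t)-e_3\|_{H^1}$ is arbitrarily small.
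\end{corollary}

Our second result describes the solutions. By scaling we may take $c=2$. We use cylindrical coordinates $x=(r\cos\gamma,r\sin\gamma,z)$, and we set
\begin{equation}\label{parameters}
k:=|n|,\qquad a:=1+A,\qquad \kappa:=\sqrt{\omega+A-1}.
\end{equation}

\begin{theorem}\label{thm: shape}
Let $c=2$ and $\Gamma:=\{r=1/2,\ z=0\}$. Up to the reflection $x_2\mapsto-x_2$, the solutions $M=M^\kappa$ of Theorem \ref{thm: main} can be chosen so that the following holds as $\kappa\to0$.
\begin{itemize}
\item[($i$)] In a fixed tubular neighbourhood of $\Gamma$, the measure $\frac12|\nabla M|^2dx$ converges weakly to $4\pi$ times the arc length on $\Gamma$. Outside this neighbourhood $M\to e_3$ uniformly.
\item[($ii$)] Along subsequences, $\kappa^{-1}e^{iz/\kappa}(M_1+iM_2)(x/\kappa)$ converges in $H^1_{\rm loc}(\{r>0\})$ to a nonzero solution of $-\Delta\mathbf f+\mathbf f=\frac a2|\mathbf f|^2\mathbf f$ of the form $\mathbf f=e^{ik\gamma}f(r,z)$.
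\end{itemize}
\end{theorem}

\begin{remark}
a) The condition $\omega+A>c^2/4$ says that the frequency lies outside the spectrum of the linear spin waves in the moving frame. We only treat frequencies close to this threshold, and the full range of existence remains open.

b) The solutions are saddle points of an action functional. We make no claim about their stability, nor do we claim that they coincide with the constrained energy minimizers computed in \cite{Cooper,Sut}.
\end{remark}

Let us explain the proof. In the normalization used below, a very thin ring of radius $r$ has action $4\pi(r-r^2)$, which has the maximum $\pi$ at $r=1/2$. A wave of small amplitude is also a maximum in one direction, that of its amplitude, at a level $\ell_0$ of order $\kappa$. We consider maps made of a ring and a small wave, maximize over one deformation for each of the two parts, and then minimize. Two estimates make this scheme work. First, a twisted ring, once centred, costs at least $\pi$ (Proposition \ref{prop: ring}); this keeps the minimization away from the boundary of the admissible set. Second, the interaction between the two parts brings the minimax level strictly below $\pi+\ell_0$ (Lemma \ref{lem: strict}); this prevents the cross-section of the ring from shrinking to a point.

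The exclusion of bubbling by a strict inequality, obtained by attaching a small harmonic sphere, is the method of Brezis and Coron \cite{BrCo}; see \cite{Mel} for its use with magnetic skyrmions. A minimax with one deformation for each component, in which the loss of a component is excluded by comparing levels, was used by Bartsch, Jeanjean and Soave \cite{BJS} for coupled Schr\"odinger equations. As in Byeon and Jeanjean \cite{ByJe}, we work near the whole set of ground states of the limit equation, so that no nondegeneracy is needed.

\section{Preliminaries}\label{sec: prelim}

From now on the speed is $2$, the numbers $k\ge1$ and $a\ge1$ in \eqref{parameters} are fixed, and $\kappa\in(0,1)$ is small. The letters $c$ and $C$ denote positive constants independent of $\kappa$.

Write $M(x)=R_{-z}U(x)$ and $y:=1-U_3$. The components of $e_3\times U_z$ and $e_3\times(e_3\times U)$ tangent to $\Sp^2$ are $U_3\,U\times U_z$ and $U_3(e_3-U_3U)$. Hence \eqref{profile} is equivalent to
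\begin{equation}\label{eq U}
\Delta U+|\nabla U|^2U+(\kappa^2-ay)(e_3-U_3U)+2y\,U\times U_z=0.
\end{equation}
We look for solutions of the form $U=R_{k\gamma}u(r,z)$, where $u$ is defined on the half-plane $\HH:=\{\zeta=r+iz:r>0\}$. Integrals over subsets of $\HH$ are taken with respect to $dr\,dz$. We write
\[
u=(\sin\theta\cos\phi,\sin\theta\sin\phi,\cos\theta),\qquad\psi:=u_1+iu_2,\qquad y=1-\cos\theta,
\]
and call $u$ \emph{symmetric} if $u_1,u_3$ are even and $u_2$ is odd in $z$. The Jacobian and the Belavin--Polyakov defect \cite{BePo} are
\[
J:=u\cdot(u_r\times u_z),\qquad \cD:=\tfrac12|u_r+u\times u_z|^2=\tfrac12|\nabla u|^2-J\le|\nabla u|^2.
\]

To define the action we split the area form $\Omega$ of $\Sp^2$; a similar device is used in \cite{JuLiWei}. Fix a smooth function $\sigma$ on $\Sp^2$, depending only on $\theta$, with $0\le\sigma\le4$, $\sigma=0$ for $\theta\le\pi/2$, and $\int\sigma\Omega=4\pi$. The $1$-forms
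\[
\alpha:=\Big(\int_0^\theta(1-\sigma(\tau))\sin\tau\,d\tau\Big)d\phi,\qquad\beta:=2\alpha-\sin^2\theta\,d\phi
\]
are smooth on $\Sp^2$, with $d\alpha=(1-\sigma)\Omega$ and $d\beta=2(y-\sigma)\Omega$. For $\theta\le\pi/2$ they equal $y\,d\phi$ and $y^2d\phi$; in particular $|\alpha|\le C\theta$ and $|\beta|\le C\theta^3$. We set
\[
L(u):=r\Big(\frac12|\nabla u|^2+V+\beta(u_z)\Big)-r^2\sigma(u)J,\qquad V:=\frac{k^2\sin^2\theta}{2r^2}+\kappa^2y-\frac a2y^2,
\]
and $S_G(u):=\int_GL(u)$, $S:=S_{\HH}$. Under a compactly supported variation with velocity $v$, the terms $\int r\beta(u_z)$ and $-\int r^2\sigma J$ have derivatives $\int2r(y-\sigma)\Omega(v,u_z)$ and $\int2r\sigma\Omega(v,u_z)$. Their sum is $-\int2ry\,v\cdot(u\times u_z)$, so the Euler--Lagrange equation of $S$ is \eqref{eq U} in $\{r>0\}$. Identities of this kind extend to $H^1$ maps, since smooth maps are dense in dimension two.

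We shall use the following known facts.

\smallskip
\noindent(F1) \emph{Degree} \cite{BrCo,BrNi}. Let $G\subset\R^2$ be a smooth bounded domain, and let $u\in H^1(G,\Sp^2)$ satisfy $\theta\le\theta_0<\pi/2$ on $\pa G$. Then $\deg(u,G):=\frac1{4\pi}\int_G\sigma(u)J$ is an integer, and $\int_{G\cap\{\theta>\theta_0\}}J$ equals $\deg(u,G)$ times the area of $\{\theta>\theta_0\}\subset\Sp^2$.

\smallskip
\noindent(F2) \emph{Limits of Jacobians} (\cite[Appendix E]{BCL}, \cite{GMS}). If $u_n\wc u$ in $H^1(G,\Sp^2)$, then along a subsequence $J(u_n)\wc J(u)+4\pi\sum_id_i\delta_{p_i}$ as measures in $G$, with finitely many points $p_i$ and nonzero integers $d_i$. Since $(1-\sigma)J=d(u^*\alpha)$ and $u_n^*\alpha\wc u^*\alpha$ in $L^2$, we also have $\sigma(u_n)J(u_n)\wc\sigma(u)J(u)+4\pi\sum_id_i\delta_{p_i}$.

\smallskip
\noindent(F3) \emph{Rigidity} \cite{BMS}. Let $\Phi(\zeta):=(2\zeta,1-|\zeta|^2)/(1+|\zeta|^2)$. If $u:\R^2\to\Sp^2$ has finite Dirichlet integral and degree one, then
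\[
\inf_{O\in SO(3),\ p\in\R^2,\ \lambda>0}\ \int_{\R^2}\big|\nabla\big(u(p+\lambda\,\cdot)-O\Phi\big)\big|^2\le C\Big(\int_{\R^2}|\nabla u|^2-8\pi\Big).
\]

\smallskip
\noindent(F4) \emph{Regularity.} A bounded vector-valued $H^1$ solution of $\Delta v=g$, with $|g|\le b_1|\nabla v|^2+b_2$ and $b_1\sup|v|\le1/4$, is of class $C^{1,1/2}$, with interior bounds depending only on $b_2$ and on the bound for $\sup|v|$; see \cite{HiWi} and \cite[Chapters VI--VII]{Gia}. In two dimensions, an $H^1$ map into $\Sp^2$ with $\Delta u+|\nabla u|^2u\in L^2$ belongs to $W^{2,p}_{\rm loc}$ for all $p<2$; see \cite{ShTo}.

\smallskip
We now turn to the limit problem. For $f:\HH\to\CC$ let
\[
\|f\|^2:=\int_\HH\Big(|\nabla f|^2+\Big(1+\frac{k^2}{r^2}\Big)|f|^2\Big)r,\qquad|f|_q^q:=\int_\HH|f|^qr,
\]
and let $\|f\|_G$ be the first norm computed on $G\subset\HH$. The map $f\mapsto e^{ik\gamma}f$ identifies $X:=\{\|f\|<\infty\}$ with a closed subspace of $H^1(\R^3,\CC)$. Let $X_s$ consist of the $f\in X$ with $f(r,-z)=\overline{f(r,z)}$. We define
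\[
I(f):=\frac12\|f\|^2-\frac a8|f|_4^4,\qquad\Sigma:=\inf_{X\setminus\{0\}}\frac{\|f\|^2}{|f|_4^2},\qquad b:=\frac{4\Sigma^2}{a^2},\qquad\mu:=\frac{ab}8.
\]
Then $I(f)\ge\mu$ whenever $|f|_4^4=b$. We put $\cK:=\{f\in X_s:|f|_4^4=b,\ I(f)=\mu\}$.

\begin{lemma}\label{lem: limit}
The set $\cK$ is not empty. Any sequence $(f_n)\subset X_s$ with $|f_n|_4^4=b$ and $I(f_n)\to\mu$ has a subsequence converging in $X$ to an element of $\cK$. Each $f\in\cK$ is a bounded critical point of $I$, and $f=\pm r^kg$ with $g$ smooth and positive on $\overline\HH$.
\end{lemma}

\begin{proof}
Take a normalized minimizing sequence for $\Sigma$. By Lions' lemma \cite{Lions}, some unit balls of $\R^3$ carry a fixed amount of its $L^2$ norm. These balls stay at bounded distance from the axis, because $|f_n|$ is axially symmetric. Thus, after translations in $z$, a subsequence has a nonzero weak limit. The Brezis--Lieb lemma \cite{BrLi} and the strict subadditivity of the square root show that the convergence is strong. If $f_n\in X_s$, then $|f_n|$ is even in $z$, so the translations are bounded. The Steiner symmetrization in $z$ of the modulus of a minimizer gives an element of $\cK$.

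If $f\in\cK$, then $\|f\|^2=\frac a2|f|_4^4$, so that $I'(f)=0$, and $e^{ik\gamma}f$ is smooth and bounded in $\R^3$. Since $|f|$ is also a minimizer, it is positive in $\HH$ and $|\nabla|f||=|\nabla f|$. Hence $f$ has constant phase, and $f=\pm|f|$ by symmetry. A smooth function of the form $e^{ik\gamma}f$ vanishes to order $k$ on the axis, so $g:=|f|/r^k$ extends to a smooth function, even in $r$. It solves
\[
-g_{rr}-\frac{2k+1}rg_r-g_{zz}+g=\frac a2r^{2k}g^3,
\]
and the strong maximum principle in $\R^{2k+3}$ gives $g>0$ on the axis too.
\end{proof}

\section{The action of a twisted ring}\label{sec: ring}

Let $\zeta_0:=1/2\in\HH$ and $\xi:=r-1/2$. In this section we bound the action from below in a strip $Z:=(0,r_1)\times\R$. The first step is to add null Lagrangians to $L$. Given $h\in C_c^\infty(0,r_1)$, we set
\begin{equation}\label{Lambda}
\Lambda(u):=\frac{r-h}2|\nabla u|^2+h\cD+rV+\Big(r-\frac{h'}2\Big)\beta(u_z)+\frac{h'}2B+\frac{h''}2y,
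\end{equation}
where $B:=y_r-\sin^2\theta\,\phi_z=-e_3\cdot(u_r+u\times u_z)$. From the definition of $\beta$,
\begin{equation}\label{null}
L(u)=\Lambda(u)+(h-r^2)\sigma J+\big[h(1-\sigma)J+h'\alpha(u_z)\big]-\tfrac12(h'y)_r,
\end{equation}
and the term in square brackets is $d(h\,u^*\alpha)$. We also set
\[
e(u):=r\big(\xi^2|\nabla u|^2+\cD\big)+\frac{\theta^2}r,\qquad F(u):=\int_Ze(u).
\]
The next lemma depends on the twist, that is, on the assumption $k\ge1$.

\begin{lemma}\label{lem: calibration}
There exist $r_1>1$, $h\in C_c^\infty(0,r_1)$, $\theta_0\in(0,1/10]$ and $c_0>0$, independent of $\kappa$, such that on $(0,r_1)$
\begin{equation}\label{h}
h\ge0,\qquad cr\xi^2\le r-h\le C\xi^2,\qquad|2r-h'|\le Cr|\xi|,\qquad\big|h-r^2-\tfrac14\big|\le C\xi^2.
\end{equation}
Moreover $\Lambda(u)\ge c_0e(u)$ at the points of $Z$ where $\theta\le2\theta_0$, and $\Lambda(u)\ge c_0e(u)-C$ at all the points of $Z$ with $r\ge1/4$.
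\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(\R,[0,1])$ take the value $1$ exactly at $0$, with $\chi''(0)<0$. Put $h(r):=r\chi(\eps\log2r)$, and take $r_1>1$ beyond the support of $h$. Then $h(1/2)=1/2$ and $h'(1/2)=1$, and \eqref{h} holds for each $\eps>0$. Since $\chi^2/(1+\chi)\le1/2$, we have
\[
\frac{(h')^2}{2(r+h)}\le\frac{1/4+C_\chi\eps}r,\qquad|h''|\le\frac{C_\chi\eps}r.
\]
The vector $u_r+u\times u_z$ is tangent to $\Sp^2$, so $|B|\le\sin\theta\sqrt{2\cD}$. Therefore
\[
\frac{|h'B|}2\le\frac{r+h}4\cD+\frac{(h')^2\sin^2\theta}{2(r+h)}\le\frac{r-h}4|\nabla u|^2+\frac h2\cD+\Big(\frac14+C_\chi\eps\Big)\frac{\sin^2\theta}r.
\]
As $k\ge1$, we can fix $\eps$ so that $(k^2/2-1/4-C_\chi\eps)\sin^2\theta-C_\chi\eps y\ge\theta^2/8$ for $\theta\le1/2$. Finally, \eqref{h} gives
\[
\Big|\Big(r-\frac{h'}2\Big)\beta(u_z)\Big|\le Cr|\xi|\theta^3|\nabla u|\le\frac{r-h}8|\nabla u|^2+C\theta^6.
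\]
Thus, for $\theta\le1/2$,
\[
\Lambda(u)\ge\frac{r-h}8|\nabla u|^2+\frac h2\cD+\frac{\theta^2}{8r}-C\theta^4,
\]
and the same inequality holds for all $\theta$ if $r\ge1/4$. Both claims follow, because $r\cD\le(r-h)|\nabla u|^2+h\cD$.
\end{proof}

Let $\delta\in(0,1/400]$, to be fixed in a moment. We denote by $D_\tau$ the disc with centre $\zeta_0$ and radius $\tau\delta$, and put $D:=D_1$. Let $\cM$ be the set of symmetric maps $u\in H^1_{\rm loc}(\HH,\Sp^2)$ such that
\begin{equation}\label{class M}
\int_\HH\big(|\nabla u|^2+(1+r^{-2})\theta^2\big)r<\infty\qquad\text{and}\qquad\theta\le\theta_0\ \text{ a.e. in }\HH\setminus D.
\end{equation}
For $u\in\cM$ we write $d(u):=\deg(u,D)$. Integrating \eqref{null}, we find
\begin{equation}\label{identity}
S_Z(u)=\int_Z\Lambda(u)+\int_D(h-r^2)\sigma(u)J.
\end{equation}
By Lemma \ref{lem: calibration} there is $C_0$, independent of $\delta$, such that
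\begin{equation}\label{bad set}
S_Z(u)\ge\pi d(u)+c_0F(u)-C_0\int_{D\cap\{\theta>2\theta_0\}}\big(1+\xi^2|\nabla u|^2\big).
\end{equation}

Now let $G$ be either $D$, or $D$ with a closed disc removed from its interior. Suppose that $\theta\le\theta_0$ on $\pa G$ and $\deg(u,G)=0$. By (F1),
\[
\int_{G\cap\{\theta>\theta_0\}}|\nabla u|^2=2\int_{G\cap\{\theta>\theta_0\}}\cD\le8F(u).
\]
The function $(\theta-\theta_0)^+1_G$ belongs to $H^1_0(D)$, so Poincar\'e's inequality bounds the area of $G\cap\{\theta>2\theta_0\}$ by $8\theta_0^{-2}\delta^2F(u)$. Since $|\xi|\le\delta$ in $D$, we can fix $\delta$ once and for all so that, in this situation,
\begin{equation}\label{outer}
C_0\int_{G\cap\{\theta>2\theta_0\}}\big(1+\xi^2|\nabla u|^2\big)\le\frac{c_0}2F(u).
\end{equation}

To move the ring, we fix $\Xi\in C_c^\infty(D_{1/2},[0,1])$, radial about $\zeta_0$ and equal to $1$ on $D_{1/4}$. For $|t|\le t_0$, with $t_0$ small, $\zeta\mapsto\zeta+t\,\Xi(\zeta)$ is a diffeomorphism of $\HH$. We define $u^t\in\cM$ by
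\[
u^t\big(\zeta+t\,\Xi(\zeta)\big):=u(\zeta).
\]
The concentration of $u$ at $\zeta_0$ is measured by
\[
Q(u):=\int_D\big(\cD+|\zeta-\zeta_0|^2|\nabla u|^2+\theta^2\big).
\]

\begin{lemma}\label{lem: Q}
For $u\in\cM$ the function $t\mapsto S_Z(u^t)$ is smooth on $[-t_0,t_0]$, and
\[
\Big|\frac12\int_D|\nabla u|^2-4\pi d(u)\Big|+\Big|\frac{d^2}{dt^2}S_Z(u^t)+8\pi d(u)\Big|\le CQ(u).
\]
\end{lemma}

\begin{proof}
The integral of $|\nabla u|^2+\theta^2$ over $D\setminus D_{1/4}$ is at most $CQ(u)$. Hence, up to errors of this size, $\frac12\int_D|\nabla u|^2$ equals $\int\Xi J=\int\Xi\sigma J-\int d\Xi\wedge u^*\alpha$, which in turn equals $4\pi d(u)$.

In $S_Z(u^t)$ we change variables, so that $t$ appears only in smooth coefficients. On $D_{1/4}$ the integrand is $L(u)$ with $r$ replaced by $r+t$, and its second derivative is $k^2\sin^2\theta/(r+t)^3-2\sigma J$. On $D_{1/2}\setminus D_{1/4}$ the second derivative is bounded by $C(|\nabla u|^2+\theta^2)$.
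\end{proof}

We can now prove the lower bound. It is important that it contains no error term, since the small wave only has an action of order $\kappa$.

\begin{proposition}\label{prop: ring}
There exists $\eps_1>0$, independent of $\kappa$, such that the following holds for $u\in\cM$.
\begin{itemize}
\item[($i$)] If $d(u)=0$, then $S_Z(u)\ge\frac{c_0}4F(u)$.
\item[($ii$)] If $d(u)=1$ and $Q(u)\le\eps_1$, then $S_Z(u^t)\ge\pi+\frac{c_0}4F(u^t)$ for some $|t|\le t_0$.
\end{itemize}
\end{proposition}

\begin{proof}
Part ($i$) follows from \eqref{bad set} and \eqref{outer} with $G=D$. For ($ii$) we take any sequence with $d(u_n)=1$ and $Q(u_n)\to0$, and show that the conclusion holds for large $n$ along a subsequence.

We have $u_n\to e_3$ in $H^1(D\setminus D_{1/2})$. Extend $\psi_n$ from $D$ to $D_2$ by inversion. On $D_2\setminus D$, project it onto $\{|\psi|\le\sin\theta_0\}$, multiply it by a cut-off function, and lift it to the northern hemisphere. In this way $u_n|_D$ is extended to a map $\hat u_n:\R^2\to\Sp^2$ of degree one, equal to $e_3$ outside $D_2$. Its Dirichlet integral tends to $8\pi$ by Lemma \ref{lem: Q}, and concentrates at $\zeta_0$. By (F3), along a subsequence there are $O\in SO(3)$, $p_n\to\zeta_0$ and $\lambda_n\to0$ such that
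\begin{equation}\label{bubble}
\nabla\big(\hat u_n(p_n+\lambda_n\,\cdot)\big)\to\nabla(O\Phi)\qquad\text{in }L^2(\R^2).
\end{equation}

Let $\rho_n^2:=\int_D\theta_n^2\to0$. We claim that $\rho_n/\lambda_n\to\infty$. Otherwise, by \eqref{bubble} and Fatou's lemma, $O\Phi$ would differ from a constant by a function in $L^2(\R^2)$. This is false, because $\Phi$ approaches its limit at infinity like $2/|\zeta|$.

Consider $v_n:=\hat u_n(p_n+\rho_n\,\cdot)$. By the claim, $\nabla v_n\to0$ in $L^2$ outside any neighbourhood of the origin. The integral of $\theta(v_n)^2$ equals $1$ on a sequence of discs which exhaust the plane. Hence $v_n\to e_3$ in $H^1_{\rm loc}(\R^2\setminus\{0\})$. By Fubini's theorem and a diagonal argument, there are discs $B_n$, with centre $p_n$ and radius $o(\rho_n)$, such that $\theta_n\le\theta_0$ on $\pa B_n$ and $\int_{D\setminus B_n}|\nabla u_n|^2\to0$. In particular $\deg(u_n,D\setminus\overline{B_n})=0$ for large $n$.

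Let $t_n:=1/2-\re p_n\to0$ and $B_n':=B_n+t_n$. We apply \eqref{bad set} to $u_n^{t_n}$. On $D\setminus\overline{B_n'}$ the last integral is controlled by \eqref{outer}. The disc $B_n'$ is centred on the line $\xi=0$, so its contribution is $o(\rho_n^2)$. Since $F(u_n^{t_n})\ge c\rho_n^2$, the proof is complete.
\end{proof}

By Lemma \ref{lem: Q} we may decrease $\eps_1$ so that
\begin{equation}\label{concave t}
\frac{d^2}{dt^2}\big(S_Z(u^t)+t^2\big)\le-2\qquad\text{if }d(u)=1\text{ and }Q(u)\le\eps_1.
\end{equation}
It will be decreased once more, independently of $\kappa$, in Lemma \ref{lem: attained}.

\section{Proof of Theorem \ref{thm: main}}

We first describe the action in the outer region $Y:=\{r>r_1\}$. Given $u$, let
\[
f_u(\zeta):=\kappa^{-1}\psi(\zeta/\kappa),\qquad Y_\kappa:=\kappa Y.
\]
Suppose that $\theta\le2\theta_0$ on a set $G$, and write $f=f_u$. Using $2y=|\psi|^2+y^2$, we find
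\begin{equation}\label{rescaled}
\kappa^{-1}S_G(u)=\frac12\|f\|_{\kappa G}^2-\frac a8\int_{\kappa G}|f|^4r+\int_{\kappa G}\mathcal R\,r,
\end{equation}
where $\kappa^4\mathcal R(\kappa\,\cdot)=\frac12|\nabla y|^2+\frac12\kappa^2y^2-\frac a2(y^2-\frac14|\psi|^4)+\beta(u_z)$. Since $\kappa|f|\le1$,
\begin{equation}\label{remainder}
\mathcal R\ge-C\big(\kappa^2|f|^6+\kappa|f|^3|\nabla f|\big),\qquad|\mathcal R|\le C\kappa|f|\big(|\nabla f|^2+|f|^2+|f|^4\big),
\end{equation}
and consequently
\begin{equation}\label{rough}
\kappa^{-1}S_G(u)\ge\frac14\|f\|_{\kappa G}^2-C\int_{\kappa G}|f|^4r.
\end{equation}
The subsets of $\R^3$ which correspond to $Y_\kappa$ and to $Y_{\kappa,R}:=Y_\kappa\setminus\{r\le R,\ |z|\le R\}$ satisfy the cone condition with one and the same cone. So their Sobolev constants are bounded independently of $\kappa$ and $R$. By \eqref{rough}, we can fix $\eps_2\in(0,b/10]$ such that
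\begin{equation}\label{tail}
S_G(u)\ge0\qquad\text{if }\ \kappa G=Y_{\kappa,R}\ \text{ and }\ \int_{\kappa G}|f_u|^4r\le\eps_2.
\end{equation}

For $f\in\cK$ we have $I((1+s)f)=\mu(2(1+s)^2-(1+s)^4)$, whose second derivative is at most $-11\mu/4$ for $|s|\le1/4$. Let $\eta_j\in C_c^\infty(\HH,[0,1])$ be even in $z$, equal to $1$ on sets which exhaust $\HH$, with $|\nabla\eta_j|\le C(1+1/r)$. Then $\eta_jf\to f$ in $X$, uniformly on the compact set $\cK$. Hence we can fix $\eta=\eta_j$ so that, with $K:=\{\eta=1\}$,
\begin{equation}\label{eta}
\int_{\HH\setminus K}|f|^4r\le\frac{\eps_2}2,\qquad\frac{d^2}{ds^2}I\big((1+s\eta)f\big)\le-2\mu\qquad\text{for }f\in\cK,\ |s|\le\frac14.
\end{equation}
We take $\kappa$ so small that $\supp\eta\subset\{r>\sqrt\kappa\}\subset Y_\kappa$. For $u\in\cM$ and $|s|\le1/4$, let $T_su$ be the map which equals $u$ in $Z$, and in $Y$ takes values in the northern hemisphere and satisfies $f_{T_su}=(1+s\eta)f_u$. It has $\theta\le2\theta_0$ in $Y$.

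The presence of the small wave is expressed by the conditions
\begin{equation}\label{wave}
\Big|\int_K|f_u|^4r-b\Big|\le\eps_2,\qquad\int_{Y_\kappa\setminus K}|f_u|^4r\le\eps_2.
\end{equation}
We introduce one admissible class without a ring and one with a ring:
\begin{align*}
\cA_0&:=\Big\{u\in\cM:\ \eqref{wave}\text{ holds},\ \int_D|\nabla u|^2\le1\Big\},\\
\cA_1&:=\big\{u\in\cM:\ \eqref{wave}\text{ holds},\ d(u)=1,\ Q(u)\le\eps_1\big\}.
\end{align*}
On $\cA_0$ we have $\int|\sigma J|\le2$, hence $d(u)=0$. Finally, we define
\[
\Pin(u):=\max_{|t|\le t_0}\big(S_Z(u^t)+t^2\big),\qquad\Pout(u):=\max_{|s|\le1/4}\Big(S_Y(T_su)+\frac{\kappa\mu}2s^2\Big),
\]
\[
\Psi_0:=S_Z+\Pout,\qquad\Psi_1:=\Pin+\Pout,\qquad\ell_d=\ell_d(\kappa):=\inf_{\cA_d}\Psi_d\quad(d=0,1).
\]
The quadratic terms in $t$ and $s$ serve to fix the position of the ring and the amplitude of the wave. They will not affect the equation.

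\begin{lemma}\label{lem: upper}
We have $\ell_0\le\kappa\mu+C\kappa^2$ for small $\kappa$.
\end{lemma}

\begin{proof}
Take $f\in\cK$, and let $u$ be the map into the northern hemisphere with $f_u=f$. Since $f$ is bounded, $u\in\cA_0$ for small $\kappa$, and \eqref{rescaled} and \eqref{remainder} give $S(T_su)=\kappa I((1+s\eta)f)+O(\kappa^2)$. The function $I((1+s\eta)f)+\mu s^2/2$ is concave by \eqref{eta} and critical at $s=0$, so its maximum is $\mu$.
\end{proof}

The next lemma locates the maps whose level is almost optimal.

\begin{lemma}\label{lem: location}
Let $d\in\{0,1\}$. For fixed $\kappa$, the functional $\Psi_d$ is bounded from below on $\cA_d$, and the integral in \eqref{class M} is bounded on its sublevel sets.

Let moreover $\kappa=\kappa_n\to0$, and let $u_n\in\cA_d$ satisfy $\Psi_d(u_n)\le\pi d+\kappa_n(\mu+o(1))$. Then, along a subsequence:
\begin{itemize}
\item[($i$)] $\|f_{u_n}-f\|_{Y_{\kappa_n}}\to0$ for some $f\in\cK$;
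\item[($ii$)] $\int_Z\theta_n^2/r\le C\kappa_n$;
\item[($iii$)] $\frac12|\nabla u_n|^2\wc4\pi d\,\delta_{\zeta_0}$ as measures in $D_4$, and $Q(u_n)\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u\in\cA_d$. By Proposition \ref{prop: ring}, \eqref{rough} and \eqref{wave}, there is $t$, with $t=0$ if $d=0$, such that
\begin{equation}\label{two bounds}
\Psi_d(u)-\Pout(u)\ge\pi d+\frac{c_0}4F(u^t)+t^2,\qquad\Pout(u)\ge\kappa\Big(\frac14\|f_u\|_{Y_\kappa}^2-C\Big).
\end{equation}
Furthermore $\int_Z\theta^2/r\le CF(u^t)$, and $\int_D|\nabla u|^2\le C$ by Lemma \ref{lem: Q}. From the definition of $L$,
\[
\frac14\int_Z|\nabla u|^2r\le S_Z(u)+C\int_Z\theta^2r+C\int_D|\nabla u|^2,
\]
where $S_Z(u)\le\Psi_d(u)-\Pout(u)$. This proves the first statement.

For the sequence $(u_n)$, \eqref{two bounds} shows that $f_n:=f_{u_n}$ is bounded for $\|\cdot\|_{Y_\kappa}$, and that $F(u_n^{t_n})+t_n^2\le C\kappa_n$ for suitable $t_n$. This gives ($ii$). It also gives $F(u_n)\to0$, since $t_n\to0$ and the energy in $D$ is bounded. Thus $u_n\wc e_3$ in $H^1(D_4)$ and $\cD(u_n)\to0$ in $L^1(D_4)$. By (F2), $\frac12|\nabla u_n|^2\wc4\pi\sum_id_i\delta_{p_i}$. The $d_i$ are positive because the limit is a positive measure, and $\sum_id_i=d$ because $\sigma(u_n)J(u_n)$ is supported in $\overline D$. If $d=1$, the single point lies on $\xi=0$ because $F(u_n)\to0$, and on $z=0$ by symmetry. This proves ($iii$).

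Let $\chi_n(r)$ vanish for $r\le\kappa r_1$, equal $1$ for $r\ge\sqrt\kappa$, and be affine in $\log r$ in between. Put $g_n:=\chi_nf_n\in X_s$. Since $r\chi_n'\to0$ uniformly, the term $k^2|f|^2/r^2$ in the norm gives
\[
\Delta_n:=\|f_n\|_{Y_\kappa}^2-\|g_n\|^2\ge-o(1).
\]
The same term bounds the $L^2$ norm of $f_n$ on $Y_\kappa\cap\{r<\sqrt\kappa\}$ by $C\sqrt\kappa$. By interpolation with $L^6$, its $L^4$ norm on that set tends to zero. By \eqref{wave}, the number $|(1+s\eta)g_n|_4^4$ is smaller than $b$ for $s=-1/4$ and larger than $b$ for $s=1/4$, so it equals $b$ for some $s=s_n$. Then \eqref{rescaled} and the first inequality in \eqref{remainder} yield
\[
\mu+o(1)\ge\kappa^{-1}\Pout(u_n)\ge I\big((1+s_n\eta)g_n\big)+\frac12\Delta_n+\frac\mu2s_n^2-o(1).
\]
The first term on the right is at least $\mu$. Hence it tends to $\mu$, while $s_n\to0$ and $\Delta_n\to0$. By Lemma \ref{lem: limit}, a subsequence of $(g_n)$ converges to some $f\in\cK$. Since $f_n=g_n$ for $r\ge\sqrt\kappa$ and $\Delta_n\to0$, we obtain ($i$).
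\end{proof}

\begin{lemma}\label{lem: attained}
For small $\kappa$ the infimum $\ell_0$ is attained. If $\ell_1<\pi+\ell_0$, then $\ell_1$ is attained as well.
\end{lemma}

\begin{proof}
Let $(u_n)\subset\cA_d$ be a minimizing sequence. By Lemma \ref{lem: location}, we may suppose that it converges a.e.\ and weakly in $H^1_{\rm loc}$ to some $u\in\cM$. The conditions \eqref{wave} pass to the limit, as do the bounds on $\int_D|\nabla u|^2$ and on $Q$.

On a bounded subset of $Y$ the action of $T_su_n$ is lower semicontinuous. On $\kappa^{-1}Y_{\kappa,R}$, with $R$ large, it is nonnegative by \eqref{tail}. Letting $R\to\infty$ and then maximizing in $s$, we get $\Pout(u)\le\liminf\Pout(u_n)$. The integrand \eqref{Lambda} is a nonnegative quadratic form in the gradient plus terms which are affine in the gradient, and it is nonnegative outside $D$. Hence
\[
\int_Z\Lambda(u^t)\le\liminf_{n\to\infty}\int_Z\Lambda(u_n^t)\qquad\text{for each }t.
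\]
It remains to examine the last term of \eqref{identity}. By (F2), along a subsequence $\sigma(u_n)J(u_n)\wc\sigma(u)J(u)+4\pi\sum_id_i\delta_{p_i}$. If there are no atoms, then $u\in\cA_d$ and $S_Z(u^t)\le\liminf S_Z(u_n^t)$ for each $t$, so $u$ is a minimizer. This is always the case for $d=0$, because then $\int|\sigma(u_n)J(u_n)|\le2$.

Suppose that $d=1$ and that there are atoms. If $\eps_1$ is small enough, the bound on $Q$ confines them to $D_{1/8}\cap\{|\xi|\le t_0\}$. By Lemma \ref{lem: Q}, $\int_D|J(u_n)|\le4\pi+C\eps_1<8\pi$, so there is exactly one atom $p$, with $d_1=\pm1$. The case $d_1=-1$ would give $d(u)=2$, which contradicts Lemma \ref{lem: Q} and the lower semicontinuity of the Dirichlet integral. Hence $d_1=1$ and $d(u)=0$.

Choose $t:=1/2-\re p$. Lemma \ref{lem: Q} gives $\int_D|\nabla u^t|^2\le C\eps_1\le1$, so $u^t\in\cA_0$. The atom of the sequence $(u_n^t)$ lies on $r=1/2$, where $h-r^2=1/4$. By \eqref{identity},
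\[
\ell_1\ge\liminf_{n\to\infty}\big(S_Z(u_n^t)+\Pout(u_n)\big)\ge\pi+\Psi_0(u^t)\ge\pi+\ell_0,
\]
contrary to the assumption.
\end{proof}

We now show that minimizers produce solutions.

\begin{proposition}\label{prop: solution}
Let $d\in\{0,1\}$ and $\kappa_n\to0$. Suppose that $\ell_d(\kappa_n)\le\pi d+\kappa_n(\mu+o(1))$, and that $\ell_d(\kappa_n)$ is attained at $u_n$. For large $n$, the maxima in the definition of $\Psi_d(u_n)$ are attained at unique points $s_n$ and $t_n$ (we put $t_n=0$ if $d=0$). If
\[
\bar u_n:=T_{s_n}u_n^{t_n},\qquad U_n:=R_{k\gamma}\bar u_n,
\]
then $U_n$ is a smooth solution of \eqref{eq U}, and $U_n-e_3$ decays exponentially with all its derivatives. Moreover $\bar u_n\to e_3$ uniformly in $\HH\setminus D$, and uniformly in $\HH$ if $d=0$.
\end{proposition}

\begin{proof}
It is enough to argue along a subsequence as in Lemma \ref{lem: location}. That lemma and \eqref{eta} show that, for large $n$, all the integral inequalities which define $\cA_d$ are strict at $u_n$. The main point is to remove the pointwise constraint in \eqref{class M}. We mostly drop the index $n$.

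\smallskip
\emph{Step 1: the bound near $\pa D$.} Let $d=1$. By Lemma \ref{lem: location}, $u_n\to e_3$ in $H^1(D_3\setminus D_{1/2})$. So there is an annulus $G=D_{\tau_2}\setminus\overline{D_{\tau_1}}$, with $1/2<\tau_1<3/4$ and $2<\tau_2<3$, such that $\theta\le\theta_0/4$ on $\pa G$ and $\deg(u,G)=0$. If $d=0$, we take $G=D_{\tau_2}$ with the same properties. We claim that $\theta\le\theta_0/2$ in $G$.

For $l\in[\theta_0/4,\theta_0/2]$, consider the Lipschitz map of $\Sp^2$ which preserves $\phi$ and replaces $\theta$ by
\[
\vartheta:=\min\Big\{\theta,\ l\,\frac{\pi-\theta}{\pi-l}\Big\}.
\]
Let $v$ be the composition of $u$ with this map in $G$, and let $v=u$ elsewhere. For large $n$ we have $v\in\cA_d$. The deformations which enter $\Psi_d$ do not act on $G$, so $S_G(u)\le S_G(v)$ by minimality. On $\{\theta>l\}$ put
\[
W:=|\nabla u|^2-|\nabla v|^2\ge\frac34|\nabla\theta|^2+(\sin^2\theta-\sin^2\vartheta)|\nabla\phi|^2.
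\]
If $\theta\le\pi/2$, then $\sin^2\theta-\sin^2\vartheta=\sin(\theta-\vartheta)\sin(\theta+\vartheta)\ge c(\theta-\vartheta)^2$. If $\theta\ge\pi/2$, then $\sin\vartheta\le\frac12\sin\theta$, and so $W\ge\frac34|\nabla u|^2$. In both cases
\[
|\beta(u_z)-\beta(v_z)|\le C\sqrt W\le\frac W4+C.
\]
Since $\deg(u,G)=0$ and $|r^2-1/4|\le4\delta$ in $G$,
\[
\Big|\int_Gr^2\sigma(u)J\Big|\le8\delta\int_{G\cap\{\theta\ge\pi/2\}}|\nabla u|^2\le\frac1{32}\int_{G\cap\{\theta>l\}}W,
\]
while $\sigma(v)=0$ in $G$. As $r\ge1/4$ and $V$ is bounded in $G$, the inequality $S_G(u)\le S_G(v)$ implies
\[
\int_G|\nabla(\theta-l)^+|^2\le C\,\mathsf m(l),\qquad\mathsf m(l):=|G\cap\{\theta>l\}|.
\]
The embedding $W_0^{1,1}(G)\subset L^2(G)$ now gives $\mathsf m(l')\le C(l'-l)^{-2}\mathsf m(l)^2$ for $l'>l$. Since $\mathsf m(\theta_0/4)\to0$ as $n\to\infty$, De Giorgi's iteration yields $\mathsf m(\theta_0/2)=0$ for large $n$.

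\smallskip
\emph{Step 2: differentiation of $\Psi_d$.} The point $t_n$ is unique by \eqref{concave t}. The term $\mathcal R$ associated with $T_su_n$ depends on $s$ only on $\supp\eta$, where its first two derivatives in $s$ also satisfy the second bound in \eqref{remainder}. On that set $f_{u_n}\to f$ in $H^1$, while $\kappa|f_{u_n}|$ is at most $1$ and tends to zero in measure. Therefore
\begin{equation}\label{C2}
\kappa^{-1}\big(S_Y(T_su_n)-S_Y(u_n)\big)\to I\big((1+s\eta)f\big)-\mu\qquad\text{in }C^2\big([-\tfrac14,\tfrac14]\big),
\end{equation}
and $s_n$ is unique by \eqref{eta}.

Let $\bar u_\eps(\zeta)=\Theta_\eps(\zeta,\bar u(\zeta))$ be a symmetric variation of $\bar u$, where $\Theta$ is smooth and $\Theta_\eps(\zeta,\cdot)$ is the identity if $\eps=0$ or if $\zeta$ is outside a compact subset of $\HH$. Define $u_\eps$ by $\bar u_\eps=T_{s_n}u_\eps^{t_n}$. The function $S(T_su_\eps^t)$ is of class $C^1$ in $(\eps,s,t)$, and the maximum point is unique at $\eps=0$. By Danskin's theorem \cite{Dan}, $\Psi_d(u_\eps)$ and $S(\bar u_\eps)$ have the same right derivative at $\eps=0$. Hence
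\begin{equation}\label{VI}
\frac d{d\eps}S(\bar u_\eps)\Big|_{\eps=0}\ge0\qquad\text{if }\theta(u_\eps)\le\theta_0\text{ outside }D\text{ for small }\eps>0.
\end{equation}

\smallskip
\emph{Step 3: the bound outside $D$.} Let $\mathcal O:=\HH\setminus\overline{D_{3/4}}$ if $d=1$, and $\mathcal O:=\HH$ if $d=0$. In the rest of the proof $\theta$, $\phi$ and $y$ refer to $\bar u$. By Step 1, $\theta\le2\theta_0$ in $\mathcal O$. Let $\nu\in C_c^\infty(\mathcal O)$ be nonnegative and even in $z$. The variation which multiplies $\tan(\theta/2)$ by $e^{-\eps\nu}$ is allowed in \eqref{VI}, and it changes $\theta$ with velocity $-\nu\sin\theta$. It gives, in the weak sense and for the Laplacian of $\R^3$,
\begin{equation}\label{subsolution}
\Delta y\ge\cos\theta\,|\nabla U|^2+\sin^2\theta\,(\kappa^2-ay+2y\phi_z)\ge\kappa^2y-Cy^2.
\end{equation}
The inequality extends across the axis, which has zero capacity. In particular $-\Delta y\le Cy$. Thus, at a point $x$ corresponding to $\HH\setminus D$ (at any point if $d=0$), $y$ is bounded by $C$ times its integral over the ball $B(x,\delta/5)$. These integrals tend to zero uniformly, by Lemma \ref{lem: location}-($ii$) and because $\int_Y|\psi|^4r\le C\kappa$. This proves the uniform convergence in the statement.

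\smallskip
\emph{Step 4: conclusion.} For large $n$ we may now use \eqref{VI} for all the variations, with both signs. So $\bar u$ is critical under symmetric variations, and hence under all of them, because $S$ is invariant under the reflection. Thus $U$ solves \eqref{eq U} weakly off the axis, and then in $\R^3$, again by capacity. Where $\theta\le2\theta_0$, the function $\mathbf u:=U_1+iU_2$ satisfies $|\Delta\mathbf u|\le|\nabla\mathbf u|^2+C$ and $|\mathbf u|\le1/5$. In $D_2$ we have $\Delta\bar u+|\nabla\bar u|^2\bar u\in L^2$. By (F4) and a bootstrap, $U$ is smooth and has bounded derivatives of all orders. Since $y\in L^1(\R^3)$, it tends to zero at infinity, and \eqref{subsolution} gives $\Delta y\ge\kappa^2y/2$ outside a ball. Hence $y$ decays exponentially, and by interpolation so do the derivatives of $U$.
\end{proof}

By Lemmas \ref{lem: upper} and \ref{lem: attained}, the proposition applies with $d=0$. In order to attach a ring to this solution, we need to know that a certain derivative does not vanish at $\zeta_0$. We use the stereographic coordinate $w:=\psi/(1+u_3)$ and the operator $\bar\pa:=\frac12(\pa_r+i\pa_z)$.

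\begin{lemma}\label{lem: nonvanishing}
If $\kappa$ is small and $u$ minimizes $\Psi_0$ on $\cA_0$, then $\re(2\bar\pa w+w)(\zeta_0)\ne0$.
\end{lemma}

\begin{proof}
Let $\kappa=\kappa_n\to0$, and let $u_n$, $U_n$ and $f=\pm r^kg\in\cK$ be as above. Notice that $\bar u_n=u_n$ in $Z$. Put
\[
\mathbf f_n(x):=\kappa^{-1}(U_{n,1}+iU_{n,2})(x/\kappa),\qquad\mathbf y_n(x):=\kappa^{-2}\big(1-U_{n,3}(x/\kappa)\big).
\]
By \eqref{wave} and Lemma \ref{lem: location}-($ii$), $\mathbf y_n$ is bounded in $L^2(\R^3)$. By \eqref{subsolution}, $-\Delta\mathbf y_n\le(C\mathbf y_n)\mathbf y_n$. Since $2>3/2$, Moser's estimate shows that $\mathbf y_n$, and hence $\mathbf f_n$, is uniformly bounded. After rescaling, \eqref{eq U} expresses $\Delta\mathbf f_n$ as a smooth function of $(\kappa,\mathbf f_n,\nabla\mathbf f_n)$, and gives $|\Delta\mathbf f_n|\le C\kappa|\nabla\mathbf f_n|^2+C$. By (F4) and the Schauder estimates, $(\mathbf f_n)$ is bounded in $C^j$ for every $j$. As $\eta=0$ near the origin, Lemma \ref{lem: location}-($i$) implies that $\mathbf f_n\to e^{ik\gamma}f$ smoothly there.

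Each $\mathbf f_n$ vanishes to order $k$ on the axis. By Taylor's formula with integral remainder, $\mathbf f_n(r,0,z)=r^kg_n(r,z)$, with $g_n\to\pm g$ in $C^1$ near the origin. Therefore
\[
\psi_n(r,z)=\kappa^{k+1}r^kg_n(\kappa r,\kappa z)\qquad\text{near }\zeta_0.
\]
Since $g(0,0)>0$, at $\zeta_0$ we have $\psi_n\ne0$, $\pa_r\psi_n=(2k+o(1))\psi_n$ and $\pa_z\psi_n=o(1)\psi_n$. The same relations hold for $w_n$, and $w_n(\zeta_0)$ is real by symmetry. Hence $\re(2\bar\pa w_n+w_n)(\zeta_0)=(2k+1+o(1))\,w_n(\zeta_0)\ne0$.
\end{proof}

\begin{lemma}\label{lem: strict}
For small $\kappa$ the class $\cA_1$ is not empty, and $\ell_1<\pi+\ell_0$.
\end{lemma}

\begin{proof}
Fix $\kappa$ small and a minimizer $u$ of $\Psi_0$. In $Z$ it is a smooth critical point of $S$ with $\theta<\theta_0$, and $Q(u)<\eps_1$ by Lemma \ref{lem: location}. In this proof the constants may depend on $u$. For $\lambda\in[-1,1]$ let $u_\lambda$ be the map with stereographic coordinate
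\[
w_\lambda:=w+\lambda v,\qquad v:=\frac{\Xi}{\zeta-\zeta_0}.
\]
If $\lambda\ne0$, then $u_\lambda\in\cM$ is smooth in $D$. The south pole has the single preimage $\zeta_0$, near which $1/w_\lambda\sim(\zeta-\zeta_0)/\lambda$. Hence $d(u_\lambda)=1$. With $\rho:=|\zeta-\zeta_0|$, in $D\setminus\{\zeta_0\}$ we have
\begin{equation}\label{pointwise}
|v|\le\frac C\rho,\qquad|\nabla v|\le\frac C{\rho^2},\qquad|\bar\pa v|+|\bar\pa w_\lambda|\le C,\qquad|\nabla w_\lambda|\le C\,\frac{1+|w_\lambda|}\rho.
\end{equation}
Recall that $|\nabla u|^2=4|\nabla w|^2/(1+|w|^2)^2$ and $\cD=8|\bar\pa w|^2/(1+|w|^2)^2$. By dominated convergence $Q(u_\lambda)\to Q(u)$, so $u_\lambda\in\cA_1$ for small $\lambda\ne0$. Clearly $\Pout(u_\lambda)=\Pout(u)$.

Let $\Lambda_0$ be the integrand \eqref{Lambda} with $\beta$ replaced by the singular form $y^2d\phi$. In terms of $w$,
\begin{multline*}
\Lambda_0=\frac{2(r-h)|\nabla w|^2+8h|\bar\pa w|^2+4h'\re(\bar w\,\bar\pa w)+(4r-2h')|w|^2\im(\bar ww_z)}{(1+|w|^2)^2}\\
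+rV+\frac{h''}2y.
\end{multline*}
The form $\alpha':=\alpha-y\,d\phi$ vanishes on the northern hemisphere, and $\beta-y^2d\phi=2\alpha'$. Thus $\Lambda-\Lambda_0=-(h-r^2)'\alpha'(u_z)$. For $\lambda\ne0$ the angle $\phi$ has winding number $-1$ around $\zeta_0$, so $d(u_\lambda^*\alpha')=-\sigma J+4\pi\delta_{\zeta_0}$ in the sense of distributions. The same holds for $u_\lambda^t$, with $\zeta_0+t$ in place of $\zeta_0$. Integrating by parts in \eqref{identity}, we obtain
\begin{equation}\label{with pole}
S_Z(u_\lambda^t)=4\pi(h-r^2)\big|_{r=1/2+t}+\int_Z\Lambda_0(u_\lambda^t)\quad(\lambda\ne0),\qquad S_Z(u^t)=\int_Z\Lambda_0(u^t).
\end{equation}
By \eqref{h}, the first term on the right is $\pi+O(t^2)$.

Let $P(\lambda):=\int_Z\Lambda_0(u_\lambda)$. The coefficients $r-h$ and $4r-2h'$ are $O(\rho^2)$ and $O(\rho)$ respectively, so \eqref{pointwise} gives $|\pa_\lambda\Lambda_0(u_\lambda)|\le C/\rho$. Hence $P$ is of class $C^1$, and we may differentiate under the integral sign. Now $w$ satisfies the Euler--Lagrange equation of $\Lambda_0$. Integrating by parts on $\{\rho>\eps\}$, we are left with a boundary term on $\{\rho=\eps\}$, to which the two terms with vanishing coefficients contribute $O(\eps)$. On that circle the product of $v$ and of the unit normal $(\zeta-\zeta_0)/\eps$ equals $1/\eps$. Since $h(1/2)=1/2$ and $h'(1/2)=1$,
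\[
P'(0)=-\lim_{\eps\to0}\int_{\{\rho=\eps\}}\frac{16h\re\bar\pa w+4h'\re w}{2\eps\,(1+|w|^2)^2}=-4\pi\,\frac{\re(2\bar\pa w+w)}{(1+|w|^2)^2}(\zeta_0).
\]
This is not zero, by Lemma \ref{lem: nonvanishing}.

Next let $N_\lambda:=\frac d{dt}S_Z(u_\lambda^t)|_{t=0}$. We have $N_0=0$, because $u$ is a smooth critical point. We compute $N_\lambda$ from \eqref{with pole}, changing variables as in Lemma \ref{lem: Q}. The region outside $D_{1/4}$ contributes $O(\lambda)$ to $N_\lambda-N_0$. In $D_{1/4}$ the integrand is $\dot\Lambda_0$, the derivative of $\Lambda_0$ with respect to its explicit dependence on $r$. By \eqref{pointwise},
\[
|\dot\Lambda_0(u_\lambda)|\le C/\rho,\qquad|\pa_\lambda\dot\Lambda_0(u_\lambda)|\le C/\rho^2.
\]
Using the first bound for $\rho\le|\lambda|$ and the second one for $\rho>|\lambda|$, we find $|N_\lambda|\le C|\lambda|\log(1/|\lambda|)$ for small $\lambda$.

By \eqref{concave t}, $\Pin(u_\lambda)\le S_Z(u_\lambda)+N_\lambda^2/4$. Altogether,
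\[
\ell_1\le\Psi_1(u_\lambda)\le\pi+\ell_0+P'(0)\lambda+o(\lambda)\qquad\text{as }\lambda\to0.
\]
It suffices to take $\lambda$ small, with sign opposite to that of $P'(0)$.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thm: main}]
By Lemmas \ref{lem: upper} and \ref{lem: strict}, for all small $\kappa$ we have $\ell_1<\pi+\ell_0\le\pi+\kappa\mu+C\kappa^2$. By Lemma \ref{lem: attained}, $\ell_1$ is attained. Proposition \ref{prop: solution} then provides, for all small $\kappa$, a smooth and exponentially localized solution $U=R_{k\gamma}\bar u$ of \eqref{eq U}. Thus $M:=R_{-z}U$ is a smooth solution of \eqref{profile} with the same decay.

The maps $R_{-\tau z}U$, $0\le\tau\le1$, form a homotopy between $U$ and $M$ which is continuous at infinity. The map $\bar u$ tends to $e_3$ on the axis and at infinity, and it has degree $\frac1{4\pi}\int\sigma(\bar u)J=1$. So it is homotopic, with fixed boundary values, to a map which sends $D$ diffeomorphically onto $\Sp^2\setminus\{e_3\}$, takes circles about $\zeta_0$ to parallels, and equals $e_3$ outside $D$. For the corresponding map on $\R^3$, the fibre of $-e_3$ is the circle $\Gamma$, and the fibre of a point of the equator is a curve which follows $\Gamma$ once while winding $k$ times around it. Hence $\mathcal H(M)=\pm k$.

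The reflection $x_2\mapsto-x_2$ preserves \eqref{profile} and changes the sign of $\mathcal H$, so both signs occur. Finally, the scaling $M\mapsto M(\lambda\,\cdot)$ changes $(c,\omega,A)$ into $(\lambda c,\lambda^2\omega,\lambda^2A)$, which gives the result for every speed.
\end{proof}

\section{Proof of Theorem \ref{thm: shape}}

Let $\kappa_n\to0$, and let $u_n$, $s_n$, $t_n$ be as in Proposition \ref{prop: solution} with $d=1$. We pass to a subsequence as in Lemma \ref{lem: location}.

\begin{lemma}\label{lem: parameters}
We have $s_n\to0$ and $t_n\to0$.
\end{lemma}

\begin{proof}
The function $I((1+s\eta)f)+\mu s^2/2$ has its only maximum at $s=0$, so $s_n\to0$ by \eqref{C2}. Let $t_n'$ be given by Proposition \ref{prop: ring}-($ii$). By \eqref{concave t} and the maximality of $t_n$,
\[
\Pin(u_n)\ge S_Z(u_n^{t_n'})+(t_n')^2+(t_n-t_n')^2\ge\pi+\tfrac12t_n^2.
\]
On the other hand $\Pin(u_n)\le\pi+C\kappa_n$, by the upper bound on $\ell_1$ and \eqref{two bounds}.
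\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thm: shape}]
In view of Lemma \ref{lem: parameters}, the conclusions of Lemma \ref{lem: location} hold for $\bar u_n$ as well. In the solid torus generated by $D_4$ we have $|\nabla M|^2=|\nabla\bar u|^2+O(\theta|\nabla\bar u|+\theta^2)$ and $dx=r\,dr\,dz\,d\gamma$. Hence part ($i$) of the theorem follows from Lemma \ref{lem: location}-($ii$), ($iii$) and from the last statement of Proposition \ref{prop: solution}. Since $M_1+iM_2=e^{-iz}e^{ik\gamma}\psi$, part ($ii$) follows from Lemma \ref{lem: location}-($i$).
\end{proof}

\end{document}
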